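\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1:}\\}{\hfill$\square$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title{Isotopy classes of hypersurfaces with second fundamental form\\ bounded in the critical norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the closed embedded hypersurfaces of $\R^{m+1}$ with $\int|A|^m\le E$ belong to at most $E^{CE}$ isotopy classes. Nothing is assumed about the volume or the distance between sheets, and for connected hypersurfaces a bound on the conformally invariant trace-free energy suffices. We then turn to surfaces in $\R^3$. Only finitely many knot types carry tori of bounded Willmore energy, and the Willmore energy of a knotted torus is at least a fixed multiple of the hyperbolic volume of the knot.
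\end{abstract}

\section{Introduction}

J.~Langer \cite{La} proved a $C^1$-compactness theorem for closed immersed surfaces in $\R^3$ whose area is bounded and whose second fundamental form $A$ is bounded in $L^p$, $p>2$. After work of K.~Corlette \cite{Co} and S.~Delladio \cite{De}, the theorem was established by P.~Breuning \cite{Br} for $m$-manifolds in every codimension, provided $p>m$. Such bounds therefore allow only finitely many diffeomorphism types.

These results leave two questions. The first concerns the scale invariant exponent $p=m$, where compactness is destroyed by bubbling. For surfaces the bubbling is described in \cite{CL}. For even $m\ge4$, D.~Martino and T.~Rivi\`ere \cite{MR} treat a stronger scale invariant Sobolev norm and point to the $L^m$ case as open.

The second question concerns the position of the manifold in space. A bound on $A$ does not keep different sheets apart, so a limit of embeddings need not be an embedding, and compactness does not control knotting. The finiteness theorems for isotopy classes known to us all use quantities that penalize near self-contact: the thickness \cite{Na,Du}, the M\"obius energy of curves \cite{FHW}, and nonlocal curvature energies above their scale invariant exponent \cite{KSM}.

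Our first main theorem shows that for hypersurfaces the local, scale invariant bound alone is enough.

\begin{theorem}[Finiteness theorem for embedded hypersurfaces]\label{T1}
Let $m\ge2$. There is a constant $C=C(m)$ such that, for every $E\ge2$, the closed smooth embedded hypersurfaces $M\subset\R^{m+1}$ with
\[
\int_M|A|^m\,d\mu\le E
\]
belong to at most $E^{CE}$ smooth isotopy classes. For connected hypersurfaces the same holds with $A$ replaced by its trace-free part $A^\circ$.
\end{theorem}

By H\"older's inequality this covers the embedded hypersurfaces in the classes of Langer and Breuning. The hypotheses cannot be relaxed in any of the following ways.
\begin{itemize}
\item The exponent cannot be lowered, even under a volume bound. For $p<m$, a handle of size $t$ contributes only $O(t^{m-p})$ to $\int|A|^p$.
\item The statement fails in codimension two, even for $p=\infty$. The $(2,2k+1)$-torus knots can be placed arbitrarily $C^2$-close to a doubly covered circle. Spinning them gives embeddings of $\Sp^1\times\Sp^{m-1}$ in $\R^{m+2}$ with bounded volume and curvature, whose complements have these knot groups as fundamental groups.
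\item The total absolute curvature $\int|\det A|$ does not suffice. It stays bounded on thin tubes around the same knots.
\end{itemize}
Nested round spheres give at least $e^{cE}$ classes for large $E$. We do not know whether the logarithm in our exponent $CE\log E$ can be removed.

Theorem \ref{T1} rests on the fact that an isotopy can turn the critical bound into a pointwise one.

\begin{theorem}[Reduction to bounded curvature]\label{T2}
Let $n=m+1\ge3$ and let $M\subset\R^n$ be a closed smooth embedded hypersurface with $\int_M|A|^m\le E$. Then $M$ is isotopic to a hypersurface $\widetilde M\subset[\frac14,\frac34]^n$ for which there is a $1$-Lipschitz function $\rho:[0,1]^n\to(0,1]$ with
\[
|A|\le\frac1\rho\ \text{ on }\widetilde M,\qquad \int_{[0,1]^n}\rho^{-n}\,dx\le CE,\qquad \int_{\widetilde M}\rho^{-m}\,d\mu\le CE^2,
\]
where $C=C(m)$.
\end{theorem}

We do not pass to a limit. First we show that in a ball of small energy each sheet is flat, however many sheets there are. We then smooth all sheets at once by an operation that preserves their order. The annuli separating very different scales are untwisted and shortened by a further isotopy, which gives Theorem \ref{T2}. Finally we encode $\widetilde M$ by finitely many integers and join any two hypersurfaces with the same code by an explicit isotopy.

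Several ingredients are borrowed. The averaging of Morse functions in Section \ref{S2} is the method of Chern and Lashof \cite{ChL}. Our use of it is a quantitative form of Banchoff's spherical two-piece property \cite{Ba}, combined with touching by convex functions as in \cite{Sa}. The smoothing is a variable-scale version of the thresholding in \cite{MBO}. The scale function and the counting of necks come from computational geometry \cite{Ru,HM}. Separating bubbles from necks to obtain finiteness follows the pattern of Anderson and Cheeger \cite{AC}, and the code in Section \ref{S5} plays the role of Langer's graph systems.

\medskip
Our second main theorem concerns surfaces and their Willmore energy $W(\Sigma)=\frac14\int_\Sigma H^2\,d\mu$, where $H=\operatorname{tr}A$. For genus $g$, the Gauss--Bonnet formula gives
\begin{equation}\label{GB}
\int_\Sigma|A|^2\,d\mu=4W(\Sigma)+8\pi(g-1).
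\end{equation}
Langevin and Rosenberg \cite{LR} and Kuiper and Meeks \cite{KM} bounded the total absolute curvature of a knotted torus, and hence its Willmore energy, from below in terms of the bridge number. This gives no finiteness, since there are infinitely many two-bridge knots. We obtain the following bound.

\begin{theorem}[Complexity of the complement]\label{T3}
There is a universal constant $C$ with the following property. If $\Sigma\subset\R^3\subset\Sp^3$ is a closed connected smooth embedded surface of genus $g$, then the closure of each component of $\Sp^3\setminus\Sigma$ has a triangulation with at most $C(W(\Sigma)+g)$ tetrahedra.
\end{theorem}

The next corollary is a counterpart, for the Willmore energy, of the theorem of Freedman, He and Wang \cite{FHW} on the M\"obius energy. For a knot $\mathcal K$, let $W(\mathcal K)$ be the infimum of $W$ over all tori in $\R^3$ that bound a tubular neighborhood of a knot of this type. Let $\|\mathcal K\|$ be the simplicial volume of its exterior.

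\begin{cor}\label{C1}
For every $\Lambda$ there are only finitely many knot types with $W(\mathcal K)\le\Lambda$. Moreover, $W(\mathcal K)\ge c\,\|\mathcal K\|$ with a universal $c>0$, and hyperbolic knots satisfy
\[
W(\mathcal K)\ \ge\ c\,\vol(\Sp^3\setminus\mathcal K).
\]
The linear growth in $\|\mathcal K\|$ is optimal.
\end{cor}

\section{Local representation by flat sheets}\label{S2}

Throughout, $m\ge2$ and $n=m+1$. A \emph{hypersurface} is a smooth compact embedded $m$-manifold $M\subset\R^n$ without boundary, not necessarily connected. It has area measure $\mu$, unit normal $\nu$, and second fundamental form $A=-d\nu$. We put
\[
\lambda(U)=\int_{M\cap U}|A|^m\,d\mu
\]
and assume $\lambda(\R^n)\le E$. Balls $B_r(x)$ are open balls of $\R^n$, and $B_r=B_r(0)$. Constants $c,C$ depend only on $m$ unless indicated otherwise. The Gauss map of each component of $M$ is onto, so each component has energy at least $m^{m/2}|\Sp^m|>2$. In particular, $M$ has at most $E$ components.

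We produce isotopies by the following criterion. If $\{(x,\tau):x\in M_\tau\}$ is a compact smooth hypersurface of $\R^n\times[\tau_0,\tau_1]$ on which $\tau$ has no critical point, then $M_{\tau_0}$ and $M_{\tau_1}$ are ambient isotopic \cite[Chapter 8]{Hi}.

A \emph{sheet} in a ball $B$ is a component $S$ of $M\cap B$. It divides $B$ into two components, its \emph{sides}. We write $\sgn_S$ for a function that equals $1$ on one side and $-1$ on the other. Two different sheets are disjoint, so their signs can be chosen with $\sgn_S\ge\sgn_{S'}$.

We also use an elementary fact of Morse theory. As the level increases, new components of a compact sublevel set appear only at local minima. Components merge only at critical points of index one, and each such point joins at most two of them.

The basic estimate says that critical points other than minima cost energy.

\begin{lemma}\label{count}
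Let $U\subset M$ be open. Let $\psi$ be smooth in a neighborhood of $U$ in $\R^n$, with $D^2\psi\ge\eta\Id$ and $|D\psi|+|D^2\psi|\le\Lambda$ on $U$, where $\eta>0$. For $b\in\R^n$ put $h_b=\psi+\langle b,\cdot\rangle$. Let $N(b)$ be the number of critical points of $h_b|_U$ that are not nondegenerate local minima. Then $h_b|_U$ is a Morse function for almost every $b$, and
\[
\int_{B_2}N(b)\,db\le C(m,\eta,\Lambda)\,\lambda(U).
\]
\end{lemma}
\begin{pf}
A point $x\in U$ is critical for $h_b|_U$ exactly when, for some $t\in\R$,
\begin{equation}\label{G}
b=G(x,t):=t\nu(x)-D\psi(x).
\end{equation}
The Hessian of $h_b|_U$ at $x$ is then $D^2\psi|_{T_xM}+tA$, and the Jacobian of $G$ is the absolute value of its determinant. Sard's theorem gives the first claim. If $|b|<2$, then $|t|\le\Lambda+2$. If in addition the Hessian is not positive definite, then $|A|\ge\eta/(\Lambda+2)$, so the Jacobian is at most $C(m,\eta,\Lambda)|A|^m$. The area formula gives the estimate.
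\end{pf}

\begin{lemma}[Number of sheets]\label{number}
For any $x$ and $r$, at most $CE$ sheets in $B_{4r}(x)$ meet $B_r(x)$.
\end{lemma}
\begin{pf}
Take $x=0$, and let $k(t)$ be the number of sheets in $B_t$ that meet $B_r$. We claim that
\begin{equation}\label{drop}
k(t)-k(2t)\le C\lambda(B_{4t}\setminus B_{t/4})\qquad\text{for }t\ge4r.
\end{equation}
By scaling assume $t=1$. For $a\in B_{1/8}$ we have $B_r\subset B_{1/2}(a)\subset B_1$ and $B_2\subset B_3(a)$. So at least $k(1)$ sheets in $B_{1/2}(a)$ meet $B_r$, while at most $k(2)$ sheets in $B_3(a)$ do. For almost every $a$, the function $|\cdot-a|^2$ therefore has at least $k(1)-k(2)$ critical points of index one in $M\cap\{\frac14<|y|<4\}$. Lemma \ref{count} with $\psi(y)=|y|^2/2$ and $b=-a$ gives (\ref{drop}).

Sum (\ref{drop}) over $t=4r,8r,\dots$. The shells have bounded overlap, and $k(t)\le E$ for large $t$. Hence $k(4r)\le CE$.
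\end{pf}

In the next lemma it is essential that $\varepsilon$ does not depend on $E$ or on the number of sheets.

\begin{lemma}[Flatness]\label{flat}
For every $\delta\in(0,1)$ there is $\varepsilon=\varepsilon(m,\delta)\in(0,1]$ such that $\lambda(B_r(x))\le\varepsilon$ implies the following.
\begin{itemize}
\item[a)] Each sheet $S$ in $B_{r/2}(x)$ that meets $B_{r/4}(x)$ lies in a slab $\{\dist(\cdot,P)\le\delta r\}$, where $P$ is an affine hyperplane. Points of $B_{r/2}(x)$ on opposite sides of the slab lie on opposite sides of $S$.
\item[b)] Two points of $M\cap B_{r/8}(x)$ that lie on one sheet in $B_{r/2}(x)$ lie on one sheet in $B_{r/4}(x)$.
\end{itemize}
\end{lemma}
\begin{pf}
Assume $B_r(x)=B_1$. Put $\eta=\delta/10$ and $\psi(y)=\eta(1-|y|^2)^{-1}$ on $B_1$. Then $D^2\psi\ge2\eta\Id$. On $B_{1/2}$ we have $D^2\psi\le9\eta\Id$ and $\psi,|D\psi|\le2\eta$. For $|b|<2$,
\[
B_{1/2}\subset\{h_b<2\}\subset\{\psi<4\}\Subset B_1 .
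\]
Apply Lemma \ref{count} to $U=M\cap\{\psi<4\}$. It gives $\int_{B_2}N\le C_\delta\varepsilon$. Call $b\in B_2$ \emph{good} if $N(b)=0$, and \emph{bad} otherwise. For good $b$, each component of $M\cap\{h_b<2\}$ contains exactly one critical point, its minimum, and meets each lower sublevel set in a connected set.

If $|b|$ is small in terms of $\eta$, some sublevel set of $h_b$ lies between $B_{1/8}$ and $B_{1/4}$. For small $\varepsilon$ there is a good $b$ with this property. This proves b).

Now let $S$ be as in a). It lies in one component of $M\cap\{h_b<2\}$. Hence for almost every bad $b$, the function $h_b$ has at most $1+N(b)\le2N(b)$ local minima on $S$.

Let $S_0=\{p\in S:|A(p)|\le\eta\}$. For $p\in S_0$ and $|t|\le1$, the point $p$ is a local minimum of $h_b|_M$ with $b=G(p,t)\in B_2$, and the Jacobian of $G$ at $(p,t)$ is at least $\eta^m$. By the area formula,
\begin{equation}\label{badfeet}
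\int_{S_0}\big|\{t\in[-1,1]:G(p,t)\text{ is bad}\}\big|\,d\mu(p)\le2\eta^{-m}\int_{B_2}N\le C_\delta\varepsilon .
\end{equation}
Also $\mu(S\setminus S_0)\le\eta^{-m}\varepsilon$.

On the other hand, $\mu(S)\ge c$ for small $\varepsilon$. To see this, fix $q\in S\cap B_{1/4}$ and put $V(t)=\mu(S\cap B_t(q))$ for $t<\frac14$. The Michael--Simon inequality \cite{MS} and H\"older's inequality give $V^{1-1/m}\le CV'+C\varepsilon^{1/m}V^{1-1/m}$ almost everywhere. Hence $V(t)\ge ct^m$.

For small $\varepsilon$, (\ref{badfeet}) now provides $p\in S_0$, $t_+\in[\frac12,1]$ and $t_-\in[-1,-\frac12]$ such that both $G(p,t_\pm)$ are good. Then $p$ minimizes both corresponding functions over all of $S$. Thus for $y\in S$,
\[
t_\pm\langle\nu(p),y-p\rangle\ge-\big(\psi(y)-\psi(p)-\langle D\psi(p),y-p\rangle\big)\ge-\tfrac92\eta|y-p|^2 .
\]
So $S$ is disjoint from the two convex sets $\{y\in B_{1/2}:\pm\langle\nu(p),y-p\rangle>9\eta|y-p|^2\}$. These touch $S$ at $p$ from opposite sides. Since $|y-p|<1$, assertion a) follows with $P=p+T_pM$.
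\end{pf}

The last lemma of this section reduces the second assertion of Theorem \ref{T1} to the first. Arguments of this kind are familiar from estimates for Betti numbers, see for instance \cite{OV}.

\begin{lemma}\label{tracefree}
If $M$ is connected, then $\int_M|A|^m\le C\big(1+\int_M|A^\circ|^m\big)$.
\end{lemma}
\begin{pf}
For almost every $e\in\Sp^m$, the function $\langle e,\cdot\rangle$ is Morse on $M$. Let $n_i$ be its number of critical points of index $i$. Connectedness gives $n_0\le1+n_1$ and $n_m\le1+n_{m-1}$. Hence $\sum_in_i\le2+3\sum_{0<i<m}n_i$. At a critical point with $0<i<m$ the form $A$ is indefinite, so $|A|\le C|A^\circ|$ there. Integrating over $e$ gives $\int|\det A|\le C(1+\int|A^\circ|^m)$. Finally $|A|^m\le C(|\det A|+|A^\circ|^m)$ pointwise, because the right-hand side is homogeneous of degree $m$ and vanishes only for $A=0$.
\end{pf}

\section{Smoothing at a variable scale}\label{S3}

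For a finite set $Z\subset\R^n$ with at least two points, let $\rho_Z(x)$ be the distance from $x$ to the second nearest point of $Z$. Equivalently, it is the least radius of a closed ball about $x$ containing two points of $Z$. This function is positive and $1$-Lipschitz.

\begin{lemma}\label{points}
For $0<\varepsilon\le1$ there is a set $Z$ with $2\le\#Z\le2E/\varepsilon$ such that $\lambda(B_{\rho_Z(x)/5}(x))\le\varepsilon$ for all $x\in\R^n$.
\end{lemma}
\begin{pf}
Let $r(x)=\sup\{r:\lambda(B_r(x))\le\varepsilon\}$, and let $D_x$ be the closed ball of radius $r(x)$ about $x$. Then $\lambda(D_x)\ge\varepsilon$, and $r$ is finite and has a positive lower bound. Choose $y_1,y_2,\dots$ successively so that $D_{y_j}$ is disjoint from the earlier balls, and $r(y_j)$ is at most twice the infimum of $r$ over all points with this property. The process stops after at most $E/\varepsilon$ steps.

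Let $Z$ consist of the points $y_j$ together with one point of each $\partial D_{y_j}$. Given $x$, let $D_{y_j}$ be the first ball that meets $D_x$. Then $r(y_j)\le2r(x)$, so both points of $Z$ in this ball lie within distance $5r(x)$ of $x$. Hence $\rho_Z(x)\le5r(x)$.
\end{pf}

The sheets of $M$ are flat at all scales below $\rho_Z$, but their slopes need not be bounded. The next lemma removes this defect without letting different sheets cross.

\begin{lemma}[Smoothing]\label{smooth}
For every $\delta_0>0$ there are a hypersurface $M'$ isotopic to $M$ and a set $Z$ with $2\le\#Z\le C(m,\delta_0)E$ such that, with $\rho=\rho_Z$,
\begin{equation}\label{smoothed}
|A|\le\frac{\delta_0}{\rho}\ \text{ on }M',\qquad \mu\big(M'\cap B_{\rho(x)/2}(x)\big)\le CE\,\rho(x)^m\ \text{ for all }x\in\R^n.
\end{equation}
\end{lemma}
\begin{pf}
Let $\delta$ be small. Take $\varepsilon$ from Lemma \ref{flat} and $Z$ from Lemma \ref{points}. A Whitney partition of unity gives a smooth function $s$ with
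\[
c\rho\le s\le\rho/100,\qquad|Ds|\le1/10,\qquad|D^2s|\le C/s .
\]
Fix a smooth radial function $\phi$ that is positive on $B_1$, vanishes outside $B_1$, and has integral one. For $\tau\in(0,1]$ write $\sigma=\tau s(y)$. Define $M_\tau$ as the set of all $y$ for which some sheet $S$ in $B_{6\sigma}(y)$ satisfies
\[
F_S(y,\tau):=\sigma^{-n}\int\phi\Big(\frac{w-y}{\sigma}\Big)\sgn_S(w)\,dw=0 .
\]
This condition does not depend on the choice of sign. It forces $S$ to meet $B_\sigma(y)$, and it depends only on $S\cap B_\sigma(y)$.

\step{Local description.} Fix $(x,\tau_0)$ and put $\sigma_0=\tau_0s(x)$. Lemma \ref{flat} applies in $B_{16\sigma_0}(x)$. If $|y-x|<\sigma_0/2$ and $\tau$ is close to $\tau_0$, then
\[
B_\sigma(y)\subset B_{2\sigma_0}(x),\qquad B_{4\sigma_0}(x)\subset B_{6\sigma}(y)\subset B_{8\sigma_0}(x).
\]
By part b) of that lemma, the sheets in $B_{6\sigma}(y)$ and those in $B_{8\sigma_0}(x)$ induce the same partition of $M\cap B_{2\sigma_0}(x)$. So for these $(y,\tau)$, the set $M_\tau$ is the union of the zero sets of the smooth functions $F_S$, where $S$ runs through the sheets in the \emph{fixed} ball $B_{8\sigma_0}(x)$ that meet $B_{2\sigma_0}(x)$. By Lemma \ref{number} there are at most $CE$ of them.

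These zero sets are disjoint. Indeed, let $S\ne S'$ and choose signs with $\sgn_S\ge\sgn_{S'}$. If $F_S(y,\tau)=0$, then $S$ meets $B_\sigma(y)$. So $\sgn_S>\sgn_{S'}$ on a nonempty open subset of this ball, and $F_{S'}(y,\tau)<0$.

\step{Estimates.} Let $P$ be the hyperplane that Lemma \ref{flat} a) assigns to $S$. Let $e$ be its unit normal and $d$ its signed distance function, oriented so that $\sgn_S=\sgn d$ wherever $|d|>16\delta\sigma_0$. Differentiating the kernel gives
\begin{equation}\label{compare}
\big|D_y^k\big(F_S-\Phi(d/\sigma)\big)\big|\le C\delta\sigma_0^{-k}\quad(k=0,1,2),\qquad \Phi(t)=\int\phi(z)\sgn(t+z_n)\,dz .
\end{equation}
The function $\Phi$ is odd and nondecreasing, with $\Phi'(0)>0$. Hence the zeros of $F_S$ lie in a slab $\{|d|\le C\delta\sigma_0\}$. In this slab,
\[
DF_S=\Phi'(0)\sigma^{-1}e+O(\delta\sigma_0^{-1}),\qquad
D^2F_S=-\Phi'(0)\sigma^{-2}(e\otimes D\sigma+D\sigma\otimes e)+O(\delta\sigma_0^{-2}).
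\]
Therefore the zero set is a graph over a subset of $P$ with slope at most $C\delta$. On its tangent planes the leading term of $D^2F_S$ is $O(\delta\sigma_0^{-2})$, so its second fundamental form is at most $C\delta/\sigma_0$.

It follows that the $M_\tau$, $\tau\in(0,1]$, are hypersurfaces and are all isotopic. For small $\delta$, the hypersurface $M'=M_1$ satisfies the curvature bound in (\ref{smoothed}). Its area in $B_{s(x)/2}(x)$ is at most $CEs(x)^m$, and the second bound follows by covering.

\step{Small $\tau$.} Since $M$ is smooth and compact, for small $\tau$ at most one sheet enters the local description. For this sheet, (\ref{compare}) holds with $P$ a tangent plane of $M$ and with $C_M\tau$ in place of $\delta$. Thus $M_\tau$ lies in a fixed tubular neighborhood of $M$ and meets each normal segment exactly once, transversally. It is a normal graph over $M$, and hence isotopic to $M$.
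\end{pf}

\section{Shortening of the necks}\label{S4}

The integral of $\rho_Z^{-n}$ is not controlled by $\#Z$, because $Z$ may contain clusters whose diameter is far smaller than their distance from the other points. We now isolate the annuli around such clusters and shorten them.

Let $K\ge100n$ be a constant, to be fixed below. For a proper subset $Y\subset Z$ with at least two points, put $d_Y=\diam Y$ and $g_Y=\dist(Y,Z\setminus Y)$. We call $Y$ a \emph{cluster} if $g_Y\ge Kd_Y$. For each cluster choose $z_Y\in Y$, and define its \emph{neck}
\[
N_Y=\{x:10\,d_Y<|x-z_Y|<g_Y/10\}.
\]
On $\overline{N_Y}$ we have
\begin{equation}\label{rhoneck}
0.9\,|x-z_Y|\le\rho_Z(x)\le1.1\,|x-z_Y| .
\end{equation}
Fix $z_1\in Z$, and let $Q$ be the closed cube with center $z_1$ and side $8\diam Z$.

\begin{lemma}\label{necks}
\begin{itemize}
\item[a)] There are at most $\#Z$ clusters. For any two necks, either their outer balls are disjoint, or the outer ball of one lies in the inner ball of the other.
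\item[b)] The set $Q\setminus\bigcup_YN_Y$ is covered by at most $C(m,K)\,\#Z$ balls of the form $B_{\rho_Z(x)/2}(x)$.
\end{itemize}
\end{lemma}
\begin{pf}
a) If two clusters intersect and $d_Y\le d_{Y'}$, then $Y\subset Y'$, because $d_Y<g_{Y'}$. So clusters are nested or disjoint, which bounds their number. If $Y\subsetneq Y'$, then $g_Y\le d_{Y'}$. If $Y\cap Y'=\emptyset$, then $|z_Y-z_{Y'}|\ge\max(g_Y,g_{Y'})$. These two inequalities give the second assertion.

b) Enumerate $Z$ as $z_1,z_2,\dots$ so that each $z_i$ has maximal distance $\ell_i$ from the set of its predecessors, and put $\ell_1=\infty$. For every $t>0$, each point of $Z$ lies within distance $t$ of some $z_i$ with $\ell_i\ge t$.

Let $x\in Q$ lie in no neck. Put $t=\rho_Z(x)$ and $Y=Z\cap\overline{B_{Kt}(x)}$. Suppose that $d_Y<t/K$. Then every point of $Y$ has distance between $t-t/K$ and $t+t/K$ from $x$. As $x\in Q$, this excludes $Y=Z$. Moreover $g_Y\ge(K-2)t$. So $Y$ is a cluster and $x\in N_Y$, a contradiction.

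Hence $Y$ contains two points at distance at least $t/K$. Within distance $t/(3K)$ of these we find two different points $z_j,z_i$ with $j<i$ and $\ell_i\ge t/(3K)$. They satisfy $\ell_i\le|z_i-z_j|\le3Kt$ and $|x-z_i|\le2Kt$. So $x$ belongs to
\[
\{y:\ \rho_Z(y)\ge\ell_i/(3K),\ |y-z_i|\le6K^2\ell_i\}.
\]
For each $i\ge2$, this set is covered by $C(m,K)$ balls of the required form.
\end{pf}

Embeddedness forces all sheets in a neck to turn together.

\begin{lemma}\label{parallel}
For every $\omega>0$ there are $\delta_0\in(0,\omega)$ and $K_0\ge4n$ with the following property. If a hypersurface $M$ satisfies $|A|\le2\delta_0/|x|$ on $\{1/K_0<|x|<K_0\}$, then its tangent planes at any two points of $\{\frac14\le|x|\le4\}$ form an angle of at most $\omega$.
\end{lemma}
\begin{pf}
Otherwise take counterexamples $M_j$ with $\delta_0\to0$ and $K_0\to\infty$. After passing to a subsequence, the two points converge to $p$ and $p'$, and the affine tangent planes converge to non-parallel hyperplanes $P$ and $P'$. Since $m\ge2$, there is a point $y\ne0$ in $P\cap P'$, and it can be joined to $p$ in $P\setminus\{0\}$ and to $p'$ in $P'\setminus\{0\}$.

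The curvature of $M_j$ tends to zero locally uniformly in $\R^n\setminus\{0\}$. So the local graph representations at the two points can be continued along these arcs, and they converge in $C^1$ to pieces of $P$ and $P'$. For large $j$ the two graphs cross transversally near $y$. This is impossible in an embedded hypersurface.
\end{pf}

We fix $\omega=\omega(m)$ so small that the next proof works. We then take $\delta_0<\frac14$ and $K_0$ from Lemma \ref{parallel}, and put $K=10^8K_0^2$ and $K_1=10^4K_0^2$. All these constants depend only on $m$.

\begin{lemma}[Shortening a neck]\label{shorten}
Let $N=\{r_0<|x|<R_0\}$ with $R_0/r_0\ge K/100$. Suppose that a hypersurface $M$ satisfies $|A|\le2\delta_0/|x|$ in $N$, and has area at most $\Lambda t^m$ in $N\cap\{t\le|x|\le2t\}$ for every $t$. Then $M$ is isotopic to a hypersurface $M^\sharp$ with the following properties.
\begin{itemize}
\item[a)] Outside $B_{R_0}$ it coincides with $M$.
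\item[b)] In $B_{R_0/K_1}$ it is the image of $M\cap B_{r_0}$ under a rotation followed by a dilation about $0$.
\item[c)] In $\{R_0/K_1\le|x|\le R_0\}$ it satisfies $|A|\le C/R_0$ and has area at most $C\Lambda R_0^m$.
\end{itemize}
\end{lemma}
\begin{pf}
Scale so that $r_0=1/K_0$, and put $R=R_0/K_0\ge10^6$. Whenever a constant multiplies $\omega$ below, it is independent of $\omega$ and $K_0$.

\step{Step 1: Untwisting.} At a local maximum of $|x|$ on $M$ one has $|A|\ge1/|x|$. So there is no such point in $N$, and if $M$ meets one sphere $\{|x|=t\}$ in $N$, it meets all larger ones.

For each $j$ with $1\le2^j\le R$, choose a unit normal $\nu_j$ of $M$ at a point of $\{2^{j-1}\le|x|\le2^{j+1}\}$, if there is such a point. For the remaining smaller $j$, repeat the first vector chosen. If no vector has been chosen, take all $\nu_j$ equal. By Lemma \ref{parallel}, the signs can be arranged so that $|\nu_j-\nu_{j+1}|\le\omega$. Choose coordinates in which the last vector is $e_n$.

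There are rotations $O_j$ with $O_j\nu_j=e_n$ and $|O_j-O_{j+1}|\le C\omega$, the last one being the identity. Interpolate them to a smooth path $O(t)$ in $SO(n)$ that is constant for $t\le1$, equals $\Id$ for $t\ge R$, and satisfies
\[
t|O'(t)|+t^2|O''(t)|\le C\omega,\qquad |O(t)-O_j|\le C\omega\ \text{ for }2^j\le t\le2^{j+1}.
\]
The diffeomorphism $x\mapsto O(|x|)x$ is isotopic to the identity and preserves the spheres about $0$. We apply it to $M$ and keep the notation. In $\{1\le|x|\le R\}$, the hypersurface now has slope at most $C\omega$ over $\R^m\times\{0\}$, and $|A|\le C\omega/|x|$.

\step{Step 2: Decomposition into graphs.} Write $x=(x',x_n)$ and $\|x\|=\max(|x'|,|x_n|)$. Fix $x_0'$ with $|x_0'|=10$. Let $c_1<\dots<c_k$ be the numbers in $(-R/3,R/3)$ with $(x_0',c_i)\in M$. A path in $\R^m$ lifts uniquely to $M$ from a given initial point, as long as the lift stays in $\{1<|x|<R\}$. Along the lift, the height changes by at most $C\omega$ times the length of the path.

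If $|c_i|>5$, lifting the segments that start at $x_0'$ gives a graph $u_i$ over the disc $\{|x'|<R/4\}$. Every point of $M$ with $|x'|=10$ and $6\le|x_n|\le0.3R$ lies on one of these graphs, as we see by lifting the segment to $x_0'$.

The points of $M$ with $|x'|=10$ and $|x_n|\le0.3R$ that lie on none of these graphs therefore form a compact covering space of the sphere $\{|x'|=10\}$. Its fibers are ordered by height, so the covering is trivial, also for $m=2$. Lifting radial segments extends its components to graphs $u_i$, $|c_i|\le5$, over the annulus $\{2<|x'|<R/4\}$.

Reversing these lifts shows that every point of $M$ with $6<\|x\|<R/4$ lies on one of the $k$ graphs. The graphs are disjoint, so $u_i<u_j$ on the common domain for $i<j$. They satisfy
\begin{equation}\label{ui}
|u_i-c_i|\le C\omega(1+|x'|),\qquad|Du_i|\le C\omega,\qquad|D^2u_i|\le\frac{C\omega}{|(x',u_i)|}.
\end{equation}
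Comparing areas over $\{R/8<|x'|<R/4\}$ gives $k\le C\Lambda$.

\step{Step 3: Flattening.} Choose a smooth $\chi:\R^n\to[0,1]$ that vanishes for $\|x\|\le20$ and for $\|x\|\ge R/8$, equals one for $40\le\|x\|\le R/16$, and satisfies $|D^l\chi|\le C|x|^{-l}$ for $l=1,2$. For $\tau\in[0,1]$, replace the graph of $u_i$ by the zero set of
\[
F_{i,\tau}(x)=x_n-\big(1-\tau\chi(x)\big)u_i(x')-\tau\chi(x)\,c_i .
\]
For $i<j$ we have $F_{i,\tau}>F_{j,\tau}$, so the zero sets are disjoint. By (\ref{ui}), $\partial_nF_{i,\tau}\ge\frac12$. Hence each zero set is a graph, with bounded slope and with $|A|\le C/|x|$. Nothing moves outside the support of $\chi$. In particular, the graphs over the annulus are unchanged near its inner boundary.

We have thus defined an isotopy. At $\tau=1$, the hypersurface consists, in $\{40\le\|x\|\le R/16\}$, of the horizontal planes $\{x_n=c_i\}$.

\step{Step 4: Enlarging the inner part.} Put $\kappa=R/10^4$. Let $\Psi_1$ be the time-one map of the vector field $(\log\kappa)\,\zeta(x)\,(x',0)$, where the cutoff function $\zeta$ equals one for $\|x\|\le R/100$ and zero for $\|x\|\ge R/32$. This map preserves each horizontal plane, and $\Psi_1(x)=(\kappa x',x_n)$ for $\|x\|\le80$.

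Next choose an increasing diffeomorphism $\gamma$ of $\R$ with $\gamma(c)=\kappa c$ for $|c|\le80$ and $\gamma(c)=c$ for $|c|\ge R/32$. Choose a cutoff function $\beta(x')\in[0,1]$ that equals one for $|x'|\le R/100$ and zero for $|x'|\ge R/32$, with $|D^l\beta|\le CR^{-l}$ for $l=1,2$. Put
\[
\Psi_2(x)=\big(x',\,(1-\beta(x'))x_n+\beta(x')\gamma(x_n)\big).
\]
The diffeomorphism $\Psi_2\circ\Psi_1$ is isotopic to the identity. It is the identity for $\|x\|\ge R/32$, and it is multiplication by $\kappa$ for $\|x\|\le80$. Let $M^\sharp$ be the image under this map of the hypersurface obtained in Step 3.

Since $\kappa r_0=R_0/K_1$, assertions a) and b) hold. In $\{80\kappa\le\|x\|\le R/32\}$, the hypersurface $M^\sharp$ consists of parts of the graphs of the functions $(1-\beta)c_i+\beta\gamma(c_i)$. These have bounded slope and curvature at most $C/R$.

The rest of the shell in c) has two parts. The inner part is the dilation by $\kappa$ of $\{|x|\ge r_0,\ \|x\|\le80\}$, and the outer part $\{\|x\|\ge R/32,\ |x|\le R_0\}$ has not moved in this step. In both, the required bounds follow from the hypotheses and Steps 1--3. This proves c).
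\end{pf}

\begin{pf}[Proof of Theorem \ref{T2}]
Apply Lemma \ref{smooth} with the constant $\delta_0$ fixed above. We obtain $M'$, a set $Z$ with $\#Z\le CE$, and $\rho=\rho_Z$.

First, $M'\subset B_{2\diam Z}(z_1)$. Indeed, at a point $x\in M'$ farthest from $z_1$ we have $|A|\ge1/|x-z_1|$. If $|x-z_1|\ge2\diam Z$, then $\rho(x)\ge|x-z_1|/2$, which contradicts (\ref{smoothed}). The outer balls of all necks lie in $B_{2\diam Z}(z_1)$ as well.

Let $Q'=Q\setminus\bigcup_YN_Y$. Lemma \ref{necks} b) and (\ref{smoothed}) give
\begin{equation}\label{thick}
\int_{Q'}\rho^{-n}\,dx\le CE,\qquad\int_{M'\cap Q'}\rho^{-m}\,d\mu\le CE^2 .
\end{equation}
By (\ref{smoothed}) and (\ref{rhoneck}), each neck satisfies the hypotheses of Lemma \ref{shorten} with $\Lambda=CE$. We shorten the necks one after another. At each step we keep $\rho$ outside the outer ball. On the inner ball we transport it, as a length, by the similarity in b). On the new shell we define it by linear interpolation along rays.

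By Lemma \ref{necks} a), each step changes the other necks, and the shells already produced, at most by a similarity. So the hypotheses persist and the constants do not accumulate.

The resulting function $\rho$ is $3$-Lipschitz, and (\ref{rhoneck}) holds on each shell. The integrals in (\ref{thick}) and the product $\rho|A|$ are invariant under similarities. On each of the at most $CE$ shells, Lemma \ref{shorten} c) gives
\[
\rho|A|\le C,\qquad\int\rho^{-n}\,dx\le C,\qquad\int\rho^{-m}\,d\mu\le CE.
\]
The new hypersurface still lies in $B_{2\diam Z}(z_1)$, and $\rho\le C\diam Z$ on $Q$. It remains to map $Q$ onto $[0,1]^n$ by a translation and a dilation, and to divide $\rho$ by a large constant.
\end{pf}

\section{Systems of sheets and construction of the isotopy}\label{S5}

We now encode a hypersurface as in Theorem \ref{T2} by the way in which its sheets separate a finite set of points.

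\begin{pf}[Proof of Theorem \ref{T1}]
By Lemma \ref{tracefree} it suffices to prove the first assertion. We may assume that $M$ is already the hypersurface $\widetilde M$ of Theorem \ref{T2}. Let $L=L(m)$ be large and put $\theta=L^{-4}$. In this proof, $C_0$ denotes constants that are independent of $L$.

\step{Step 1: The cubes.} Subdivide $[0,1]^n$ dyadically. A cube is split whenever its side exceeds $\theta$ times the value of $\rho$ at its center. Let $V$ be the set of centers of the final cubes, and let $\ell_v$ be the side of the cube with center $v$. Then
\[
\theta\rho(v)/3\le\ell_v\le\theta\rho(v),\qquad\#V\le C\int\rho^{-n}\le CE .
\]
The subdivision is determined by a sequence of at most $2\#V$ binary decisions. So at most $e^{CE}$ subdivisions occur. After an arbitrarily small translation of $M$, we may assume $M\cap V=\emptyset$.

The cubes meeting $B_{100L\ell_v}(v)$ have sides between $\ell_v/4$ and $4\ell_v$, and $|A|\le2\theta/\ell_v$ in this ball. If the ball meets $M$, it lies in $[0,1]^n$.

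By a \emph{sheet at $v$} we mean a sheet in $B_{10L\ell_v}(v)$ that meets $B_{L\ell_v}(v)$. We use the graph representation for bounded curvature (see \cite{La} and \cite[Section 2]{Br}). It shows that a sheet at $v$ is a graph over a subset of a hyperplane, with height at most $\ell_v$ and slope at most $C_0L^{-3}$. The squared distance from a point of $B_{10L\ell_v}(v)$ is convex in these graph coordinates. So the sheet meets each smaller ball inside $B_{10L\ell_v}(v)$ in a connected set, and sheets at nearby centers can be identified by their traces. Each sheet at $v$ contributes at least $c$ to $\int_M\rho^{-m}$. Hence there are at most $CE^2$ of them.

\step{Step 2: The code.} The two sides of a sheet at $v$ split the set $V_v=V\cap B_{L\ell_v}(v)$, which has at most $C$ elements. For each $v$, and each unordered splitting of $V_v$ into two nonempty parts, record the number of sheets at $v$ that induce it. These numbers, together with the subdivision, form the \emph{code} of $M$. The number of codes is at most
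\[
e^{CE}(CE^2)^{CE}\le E^{C'E}.
\]
It remains to show that two hypersurfaces $M_0$ and $M_1$ with the same code are isotopic.

\step{Step 3: Matching the sheets.} Let $w,w'\in V_v$. The sheets at $v$ that separate $w$ from $w'$ are linearly ordered by inclusion of their sides containing $w$. The splittings they induce form a chain. Hence the list of these splittings, in this order and with multiplicities, is determined by the code.

If $S$ is the $j$-th sheet of $M_0$ in this order, let $S^*$ be the $j$-th sheet of $M_1$. Then $S$ and $S^*$ induce the same splitting. They also have the same position, counted from a given side, among all sheets that induce it. This second description shows that $S^*$ does not depend on the pair $w,w'$ separated by $S$.

Thus $S\mapsto S^*$ is a bijection between the sheets of $M_0$ and of $M_1$ at $v$ that split $V_v$ nontrivially. The first description shows that the bijections at $v$ and $v'$ agree on all sheets separating two points of $V_v\cap V_{v'}$.

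\step{Step 4: Interpolation.} Let $d_S$ and $d_{S^*}$ be the signed distance functions, taken positive on the same part of the splitting. They are smooth on $B_{L\ell_v}(v)$. For $\tau\in[0,1]$ define
\begin{equation}\label{interp}
M_\tau\cap B_{L\ell_v/10}(v)=\bigcup_S\big\{(1-\tau)d_S+\tau d_{S^*}=0\big\}\cap B_{L\ell_v/10}(v).
\end{equation}
Let $y$ be a point of one of these zero sets. Then $d_S(y)\,d_{S^*}(y)\le0$. Both sheets lie within $\ell_v$ of hyperplanes, and they split $V_v$ in the same way. Moreover, every ball of radius $C_0\ell_v$ in $B_{L\ell_v}(v)$ contains a point of $V_v$. So the symmetric difference of the two corresponding half-spaces contains no ball of radius $C_0\ell_v$ inside $B_{L\ell_v}(v)$. It follows that
\begin{equation}\label{close}
|d_S(y)|+|d_{S^*}(y)|\le C_0\ell_v,\qquad|Dd_S(y)-Dd_{S^*}(y)|\le C_0/L .
\end{equation}
By the second inequality, zero is a regular value of the interpolated function.

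By the first inequality, $S$ separates two points of $V$ within distance $C_0\ell_v$ of $y$. For large $L$, these belong to $V_{v'}$ for every $v'$ with $y\in B_{L\ell_{v'}/10}(v')$. By Step 3, the definitions (\ref{interp}) therefore agree on overlaps.

Finally, suppose $y$ lies in the zero sets belonging to two different sheets $S$ and $S'$. These sheets are disjoint, nearly flat, and pass within $C_0\ell_v$ of $y$. So they form an angle of at most $C_0/L$, and they separate a common pair $w,w'\in V_v$. Take all four distance functions negative at $w$, and let $S$ precede $S'$. Then $S^*$ precedes $(S')^*$. Hence $d_S(y)>d_{S'}(y)$ and $d_{S^*}(y)>d_{(S')^*}(y)$, so the two interpolated functions cannot both vanish at $y$. This contradiction shows that the zero sets are disjoint.

Every sheet meeting $B_{L\ell_v/10}(v)$ splits $V_v$ nontrivially. So for $\tau=0$ and $\tau=1$, formula (\ref{interp}) gives back the original hypersurfaces. The family $M_\tau$ satisfies the isotopy criterion of Section \ref{S2}, and the proof is complete.
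\end{pf}

\section{Knotted surfaces in $\R^3$}

In this section $m=2$. We bring the surface into normal position in the sense of Kneser and Haken \cite{Ha}. The number of normal discs may exceed $CE$. However, all but $CE$ of the complementary pieces form an interval bundle, and this bundle can be retriangulated. The device is standard in the theory of normal surfaces, see for instance \cite{Lac}.

\begin{pf}[Proof of Theorem \ref{T3}]
Let $E=\int_\Sigma|A|^2$. By (\ref{GB}), $E\le C(W(\Sigma)+g)$. We may replace $\Sigma$ by the surface of Theorem \ref{T2}. We use the cubes from Step 1 of Section \ref{S5}, with $L$ large.

\step{Step 1: Normal position.} Subdivide each face of a cube by the faces of its smaller neighbors. Subdivide each edge of the resulting squares by all cube vertices lying on it. Then cone each square, and afterwards each cube, from its center. Adjacent cubes have comparable sizes, so only finitely many shapes of tetrahedra occur up to similarity, independently of $L$.

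Coning the boundary of $[0,1]^3$ to infinity gives a triangulation of $\Sp^3$ with $T\le CE$ tetrahedra. After a small translation, $\Sigma$ avoids its vertices.

For a sheet $S$ at $v$, let $\hat d_S$ be the function that is affine on each tetrahedron near $v$ and agrees with $d_S$ at the vertices. Since $|D^2d_S|\le C_0\theta/\ell_v$, we have
\[
|\hat d_S-d_S|\le C_0\theta\ell_v,\qquad|D\hat d_S-Dd_S|\le C_0\theta .
\]
Interpolation preserves strict inequalities between functions. So the zero sets of $(1-\tau)d_S+\tau\hat d_S$ are disjoint for different sheets. They are Lipschitz graphs over fixed planes, they depend continuously on $\tau$, and they agree on overlaps.

They therefore define a locally flat isotopy, which extends to an ambient topological isotopy \cite{EK}. Hence we may assume that $\Sigma$ meets each tetrahedron in disjoint flat triangles and quadrilaterals that avoid the vertices.

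\step{Step 2: Counting pieces.} In each tetrahedron at most five types of such discs occur, namely four types of triangles and one type of quadrilateral. Consecutive discs of the same type bound a prism. There are at most six other pieces in the tetrahedron, and each has a bounded number of faces. We call them \emph{exceptional}.

Let $X$ be the closure of a component of $\Sp^3\setminus\Sigma$. Glue the prisms in $X$ along those side faces that two prisms have in common. The result is an interval bundle over a compact surface $F$. Each edge of $\partial F$ corresponds to a face of an exceptional piece, so $\partial F$ has at most $CT$ edges.

The surface $F$ has no closed component. Otherwise $X$ would be an interval bundle over a closed surface. As $\partial X$ is connected, the zero section would be a one-sided closed surface in $\Sp^3$, which is impossible. Hence $F$ has at most $CT$ components.

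The endpoints of the intervals form a double cover of $F$ whose interior embeds in $\Sigma$. This cover has total genus at most $g$ and at most $CT$ boundary circles. Therefore $|\chi(F)|\le C(T+g)$.

It follows that $F$ can be divided into at most $C(T+g)$ triangles without changing the edges of $\partial F$. Replace the old prisms by the prisms over these triangles. Then $X$ is divided into at most $C(T+g)$ cells, each with a bounded number of faces. Two barycentric subdivisions give a triangulation with at most $C(T+g)\le C(W(\Sigma)+g)$ tetrahedra.
\end{pf}

\begin{pf}[Proof of Corollary \ref{C1}]
For tori, (\ref{GB}) reads $\int|A|^2=4W$. The isotopy class of the boundary of a tubular neighborhood determines the knot type. So the first assertion follows from Theorem \ref{T1}.

The simplicial volume of the exterior is at most the number of tetrahedra in any of its triangulations. For a hyperbolic knot it equals $\vol(\Sp^3\setminus\mathcal K)/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron, by the theorem of Gromov and Thurston \cite{Gr}. Both inequalities now follow from Theorem \ref{T3}.

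For optimality, let $\mathcal K_k$ be the connected sum of $k$ figure-eight knots. Simplicial volume is additive under connected sum \cite{So}, so $\|\mathcal K_k\|=2k$. Place $k$ congruent knotted arcs along a line and close them up. This gives a curve of length at most $Ck$ and bounded curvature that has an embedded tube of fixed radius. The boundary of this tube shows that $W(\mathcal K_k)\le Ck$.
\end{pf}

\end{document}
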